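\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem*{mainloop}{Theorem \ref{theorem:loop}}
\newtheorem*{mainK}{Corollary \ref{corol:K}}
\newtheorem*{mainplus}{Theorem \ref{theorem:plus}}
\newtheorem*{mainA}{Theorem \ref{theorem:typeA}}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rmq}[theorem]{Remark}
\newtheorem{exmp}[theorem]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Symp}{\mathrm{Sp}}
\newcommand{\KMW}{\mathbf K_2^{\mathrm{MW}}}
\newcommand{\pia}{\pi^{\A^1}}
\newcommand{\fl}{\longrightarrow}
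\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Smooth models of motivic loop spaces]{Smooth models of motivic loop spaces via cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in characteristic zero, the motivic loop space of a split simple simply connected group is an increasing union of explicit smooth affine cluster varieties. Consequently, $K_2$ of a smooth affine variety is a set of polynomial homotopy classes of morphisms to such a union. For $\SL_2$ the varieties are the cluster varieties of type $A_{2n}$. We show that their polynomial simplices compute the plus construction of $\SL_2$ of a field, we split their motivic suspensions, and we determine the homotopy type of their complex points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

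Motivic homotopy theory was founded by Morel and Voevodsky \cite{MV} in order to apply the methods of algebraic topology to smooth varieties. One of its first theorems states that $K_0$ is represented by $\Z$ times the infinite Grassmannian. It follows that $K_1$ is represented by the infinite general linear group. Both objects are increasing unions of smooth varieties, and this is what allows one to study them geometrically.

The next group, $K_2$, is represented by the simplicial loop space of the special linear group. This loop space is produced by a localization, and nothing in its definition relates it to smooth varieties. Asok, Doran and Fasel asked which motivic spheres have smooth models \cite{ADF}. We consider the same problem for loop spaces: \emph{given a split simple simply connected group $G$, is $\Omega G$ motivically equivalent to an increasing union of smooth varieties?} We know of no printed conjecture about the answer, and the existing models do not provide one. The polynomial loops of Karoubi and Villamayor \cite{KV} form an ind-scheme, but it comes with no exhaustion by smooth varieties. The affine Grassmannian has the expected complex points, but Bachmann showed that it models the $\Gm$-loop space \cite{Ba}, which is a different object.

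Our answer comes from cluster varieties. Their cohomology was studied by Chapoton \cite{Ch}, Lam and Speyer \cite{LS}, and Galashin and Lam \cite{GL}. In type $A$, Scroggin computed the cohomology ring with complex coefficients \cite{Sc}. More recently, Hlavinka considered their Chow groups and motives \cite{Hl}, and Liu and Liu their vector bundles \cite{LL}. Here we are concerned with their unstable homotopy types.

We attach to $G$ a sequence of smooth affine varieties $X_N$, obtained from double Bott--Samelson cells by setting the frozen variables equal to $1$, and we prove that their union is $\Omega G$. When $G$ has rank at least two, polynomial homotopies already suffice: no further localization is needed. Rank one behaves differently. There the $X_N$ are the cluster varieties of type $A$, and their polynomial simplices over a field $F$ see the plus construction of the discrete group $\SL_2(F)$. The motivic equivalence still holds, by a separate argument.

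The main step is a comparison between unreduced words and elements of a free product (Lemma \ref{lem:words}). The use of products of elementary matrices to describe polynomial loops goes back to \cite{KV} and to Jardine \cite{Ja}, and it is close in spirit to the Sturm sequences of Barge and Lannes \cite{BL}. Over $\C$, fibres of such product maps were studied by Ivarsson and Kutzschebauch \cite{IK}. A topological link between our varieties and loop groups is also suggested by non-abelian Hodge theory \cite{BBMY}, although that correspondence is not algebraic.

Section \ref{section:background} collects the results that we quote and states our theorems. Smoothness of $X_N$ is proved in Section \ref{section:smooth}, and the comparison with free products in Section \ref{section:words}. Section \ref{section:plus} treats polynomial simplices in rank one. The loop space theorem and its consequences occupy Section \ref{section:loop}. In Section \ref{section:typeA} we describe the individual varieties of type $A_{2n}$.

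\section{Background and main results}\label{section:background}

\subsection{Motivic spaces}
We fix a field $k$ of characteristic zero. A \emph{space} is a simplicial presheaf on smooth affine $k$-schemes, and we write $\mathcal F(R)$ for $\mathcal F(\Spec R)$. Values on local rings and function fields are defined by filtered colimits. Let $L$ be the localization with respect to Nisnevich descent and $\A^1$-invariance. It commutes with finite products and gives the category of \cite{MV}. The Nisnevich homotopy sheaves of $L\mathcal F$ are denoted by $\pia_i\mathcal F$. For an algebraic group $G$, the \emph{motivic loop space} $\Omega G$ is the simplicial loop space of $LG$.

Put $R[\Delta^n]=R[t_0,\ldots,t_n]/(t_0+\cdots+t_n-1)$. For a presheaf of sets $\mathcal F$, let
$$\Sing\mathcal F(R)=\mathcal F(R[\Delta^\bullet]).$$
The map $\mathcal F\to\Sing\mathcal F$ is a motivic equivalence. The set $\pi_0\Sing\mathcal F(R)$ is the quotient of $\mathcal F(R)$ by polynomial homotopy. We call $\mathcal F$ \emph{naive} if $\Sing\mathcal F(R)\to L\mathcal F(R)$ is a weak equivalence for every smooth $k$-algebra $R$. We shall use the following facts.

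\begin{enumerate}
\item[(M1)] The map $\mathcal F\to\pia_0\mathcal F$ is surjective on Nisnevich stalks \cite[\S 2, Corollary 3.22]{MV}.
\item[(M2)] If $\pia_0$ of a pointed space is trivial on all finitely generated fields over $k$, then it is trivial \cite[Lemma 6.1.3]{Mo1}.
\item[(M3)] If $H$ is a presheaf of groups and $\pia_0H$ is strongly $\A^1$-invariant, then the canonical map $LH\to\Omega LBH$ is an equivalence \cite[Theorem 6.46]{Mo2}.
\item[(M4)] The sheaf $\pia_1(\Sigma\,\Gm\wedge\Gm)$ is the Milnor--Witt sheaf $\KMW$, which is strongly $\A^1$-invariant. The loop given by a pair of units $(a,b)$ is the symbol $[a][b]$ \cite[Chapter 7]{Mo2}. These symbols generate the stalks of $\KMW$ \cite{GSZ}.
\end{enumerate}

\subsection{Chevalley groups}
Let $G$ be a split simple simply connected group over $k$, of rank $r$ and Coxeter number $h$. Fix a pinning, with maximal torus $T$, roots $\Phi$, simple roots $\alpha_1,\ldots,\alpha_r$, root elements $x_\beta(z)$ and opposite maximal unipotent subgroups $U,U_-$. Let $E(R)\subset G(R)$ be the subgroup generated by all $x_\beta(z)$ with $z\in R$.

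\begin{enumerate}
\item[(G1)] If $R$ is local, then $E(R)=G(R)$ \cite{Ma}.
\item[(G2)] The group $G$ is naive \cite[\S 4.3]{AHW}.
\item[(G3)] If $r\geq2$ and $R$ is a smooth $k$-algebra, then
$$G(R[x_1,\ldots,x_n])=G(R)\,E(R[x_1,\ldots,x_n])$$
for all $n$ \cite[Theorem 1.3]{St}.
\end{enumerate}
Statement (G3) is false for $\SL_2$, already when $R=k$ and $n=2$ \cite{Co}.

\subsection{The varieties $X_N$}
Set
$$\dot s_i=x_{\alpha_i}(-1)x_{-\alpha_i}(1)x_{\alpha_i}(-1),\qquad b_i(z)=x_{\alpha_i}(z)\dot s_i.$$
The element $\dot c=\dot s_1\cdots\dot s_r$ lifts the Coxeter element $c=s_1\cdots s_r$ and satisfies $\dot c^{2h}=1$. Let $(i_1,i_2,\ldots)$ be the periodic sequence $(1,\ldots,r,1,\ldots,r,\ldots)$.

\begin{defi}
For $N\geq1$ prime to $h$, we put
$$X_N=\{z\in\A^{rN}\mid b_{i_1}(z_1)\cdots b_{i_{rN}}(z_{rN})\in U_-U\}.$$
Appending $2hr$ zeros is a closed immersion $X_N\to X_{N+2h}$. We denote by $X_\infty$ the union of the presheaves $X_{N+2hm}$, $m\geq0$.
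\end{defi}

Our results hold for every initial value of $N$, so we omit it from the notation $X_\infty$. The subvariety $U_-U\subset G$ is closed, being the locus where the $r$ generalized principal minors equal $1$. If one only asks that these minors be invertible, one obtains an open subset $Y_N\subset\A^{rN}$. This is a double Bott--Samelson cell, with a cluster structure in which the minors are the frozen variables \cite{SW}. We shall not need mutations.

\begin{exmp}\label{exmp:SL2}
For $G=\SL_2$ we have $b_1(z)=\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$. The upper left entry of $b_1(z_1)\cdots b_1(z_m)$ is the continuant $P_m$, given by
$$P_{-1}=0,\qquad P_0=1,\qquad P_m=z_mP_{m-1}-P_{m-2}.$$
Thus $X_N$ is the hypersurface $P_N=1$. By Dupont's presentation \cite[\S 4]{Du}, its coordinate ring is the coefficient-free cluster algebra of type $A_{N-1}$ over $k$.
\end{exmp}

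\subsection{Main results}
The problem of the introduction has a positive answer for every $G$.

\begin{mainloop}
The $X_N$ are smooth affine varieties, and $X_\infty$ is motivically equivalent to $\Omega G$. If $r\geq2$, then $X_\infty$ is naive.
\end{mainloop}

\begin{mainK}
Let $R$ be a smooth $k$-algebra of dimension $d$, let $i\geq0$, and take $G=\SL_n$ with $n\geq d+i+3$. Then $\pi_i\Sing X_\infty(R)\simeq K_{i+2}(R)$. In particular, $K_2(R)$ is the set of polynomial homotopy classes of morphisms $\Spec R\to X_\infty$.
\end{mainK}

In rank one, polynomial simplices have the following description.

\begin{mainplus}
Let $G=\SL_2$. For every field $F\supset k$, there is a weak equivalence $\Sing X_\infty(F)\simeq\Omega^2B\SL_2(F)^+$.
\end{mainplus}

Finally, write $J_n(S^2)$ for the $n$-th stage of the James construction, that is, the $2n$-skeleton of $J(S^2)\simeq\Omega S^3$.

\begin{mainA}
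Let $X_{2n+1}$ be the cluster variety of type $A_{2n}$.
\begin{enumerate}
\item There is a motivic equivalence $\Sigma X_{2n+1}\simeq\bigvee_{i=1}^n\Sigma\,\Gm^{\wedge 2i}$.
\item There is a homotopy equivalence $X_{2n+1}(\C)\simeq J_n(S^2)$.
\end{enumerate}
\end{mainA}

\section{Products of root elements and smoothness}\label{section:smooth}

Put $\beta_j=s_{i_1}\cdots s_{i_{j-1}}(\alpha_{i_j})$. We have $\beta_{j+r}=c(\beta_j)$, and the $c$-orbits of $\beta_1,\ldots,\beta_r$ cover $\Phi$ \cite[VI, \S 1, Proposition 33]{Bou}. Hence \emph{every root occurs infinitely often} in the sequence $(\beta_j)$.

Moving all the $\dot s_i$ to the right, we find
$$b_{i_1}(z_1)\cdots b_{i_{rN}}(z_{rN})=x_{\beta_1}(\pm z_1)\cdots x_{\beta_{rN}}(\pm z_{rN})\,\dot c^N,$$
where the sign of $z_j$ depends only on $j$. In this section and the next, we absorb these signs into the coordinates. Let $\A^\infty(R)$ be the set of finitely supported sequences in $R$, and put
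$$\Psi:\A^\infty\fl G,\qquad\Psi(z)=x_{\beta_1}(z_1)x_{\beta_2}(z_2)\cdots.$$
With $V=U_-U\dot c^{-N}$, we then have
\begin{equation}\label{eq:preimage}
X_\infty=\Psi^{-1}(V).
\end{equation}

\begin{prop}\label{prop:smooth}
For $N$ prime to $h$, there is an isomorphism $Y_N\simeq T\times X_N$. In particular, $X_N$ is a smooth irreducible affine variety of dimension $r(N-1)$ with a rational point.
\end{prop}
\begin{proof}
If $g\in G(k)$ lies in the big cell $U_-TU$, then so does $gb_i(z)$ for all but one $z\in k$. Hence $Y_N(k)\neq\emptyset$. Let $\delta:Y_N\to T$ send $z$ to the torus component of $\Psi(z)\dot c^N$, so that $X_N=\delta^{-1}(1)$.

The adjoint torus $T_{\rm ad}$ acts on $\A^{rN}$ by $z_j\mapsto\beta_j(t)z_j$, and $\Psi(t\cdot z)=t\Psi(z)t^{-1}$. It follows that $Y_N$ is stable and that
$$\delta(t\cdot z)=\delta(z)\kappa(t),\qquad\kappa(t)=t\dot c^{-N}t^{-1}\dot c^N.$$
On cocharacters, the homomorphism $\kappa:T_{\rm ad}\to T$ is the map $1-c^{-N}$ from the coweight lattice $P^\vee$ to the coroot lattice $Q^\vee$. Since $c^{-N}$ and $c$ generate the same group, its image is $(1-c)P^\vee$. The fundamental coweights satisfy
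$$(1-c)\omega_i^\vee=s_1\cdots s_{i-1}(\alpha_i^\vee)\in\alpha_i^\vee+\sum_{j<i}\Z\alpha_j^\vee,$$
so this image is $Q^\vee$. Thus $\kappa$ is an isomorphism, and so is the action map $T_{\rm ad}\times X_N\to Y_N$.
\end{proof}

\section{Words and free products}\label{section:words}

For a $k$-algebra $R$, let $\Gamma(R)$ be the free product of copies of the additive group of $R$, indexed by $\Phi$. We write $\langle a\rangle_\beta$ for the element $a$ of the copy $\beta$. The map $\Psi$ factors as
$$\A^\infty\xrightarrow{\ q\ }\Gamma\xrightarrow{\ \pi\ }G,\qquad q(z)=\langle z_1\rangle_{\beta_1}\langle z_2\rangle_{\beta_2}\cdots,\qquad\pi(\langle a\rangle_\beta)=x_\beta(a).$$
The image of $\pi$ is $E$, and we denote its kernel by $H$. The map $q$ is surjective on $R$-points because every root occurs infinitely often.

For $t\in R$, let $m_t$ be the endomorphism of $\Gamma(R)$ that sends $\langle a\rangle_\beta$ to $\langle ta\rangle_\beta$. It satisfies
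\begin{equation}\label{eq:scaling}
q(tz)=m_t(q(z)).
\end{equation}
A polynomial homotopy with parameter $t$ gives a simplicial homotopy on $\Sing$: over the simplex $\phi:[m]\to[1]$ of $\Delta^1$, substitute $t=\sum_{\phi(i)=1}t_i$. Applied to $m_t$, this shows that $\Sing\Gamma(R)$ is contractible.

\begin{lem}\label{lem:words}
Let $R$ be a $k$-algebra and $S$ a simplicial subset of $\Sing\Gamma(R)$. Then $q^{-1}(S)\to S$ is a weak equivalence.
\end{lem}
\begin{proof}
A map of simplicial sets is a weak equivalence if its pullback over every simplex is weakly contractible \cite[Lemma 1.4.A]{Wa}. So fix $\sigma\in\Gamma(R[\Delta^n])$ and consider the corresponding pullback $P$. An $m$-simplex of $P$ is a pair $(\theta,w)$, where $\theta:[m]\to[n]$ is nondecreasing, $w\in\A^\infty(R[\Delta^m])$ and $q(w)=\theta^*\sigma$.

Choose $s\in\A^\infty(R[\Delta^n])$ with $q(s)=\sigma$. In particular, $P$ is nonempty. Let $\ell$ be large enough for $s$ to be supported in $[1,\ell]$, and let $P^\ell\subset P$ consist of the pairs for which $w$ is supported in $[1,\ell]$. Every finite simplicial subset of $P$ lies in some $P^\ell$. It therefore suffices to show that $P^\ell\to P$ is null-homotopic.

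Since every root occurs infinitely often, we can choose integers
$$\ell<a_\ell<\cdots<a_1<e_1<\cdots<e_\ell\qquad\text{with}\qquad\beta_{a_j}=\beta_{e_j}=\beta_j.$$
For vectors $x,y,z$ of length $\ell$, let $(x\,|\,y\,|\,z)$ be the sequence with $x_j$ in position $j$, $-y_j$ in position $a_j$, $z_j$ in position $e_j$, and zeros elsewhere. Then
$$q(x\,|\,y\,|\,z)=q(x)\,q(y)^{-1}q(z).$$
Given $(\theta,w)$ in $P^\ell$, put $v=\theta^*s$, so that $q(w)=q(v)$. Consider the two polynomial families
$$(w\,|\,tv\,|\,tv)\qquad\text{and}\qquad(tw\,|\,tv\,|\,v).$$
The first has image $q(w)=\theta^*\sigma$ in $\Gamma(R[\Delta^m][t])$. By \eqref{eq:scaling} we have $q(tw)=q(tv)$, so the second has image $q(v)=\theta^*\sigma$ as well. Both formulas commute with faces and degeneracies. They thus define simplicial homotopies $P^\ell\times\Delta^1\to P$.

The first homotopy joins $(w\,|\,0\,|\,0)=w$ to $(w\,|\,v\,|\,v)$, and the second joins the latter to $(0\,|\,0\,|\,v)$. Hence $P^\ell\to P$ is homotopic to the map $(\theta,w)\mapsto(\theta,(0\,|\,0\,|\,\theta^*s))$, which factors through $\Delta^n$.
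\end{proof}

\begin{prop}\label{prop:elementary}
There is a morphism $X_\infty\to H$ such that, naturally in the $k$-algebra $R$,
$$\Sing X_\infty(R)\xrightarrow{\ \sim\ }\Sing H(R)\simeq\Omega\Sing E(R).$$
\end{prop}
\begin{proof}
By \eqref{eq:preimage} and Lemma \ref{lem:words}, the map $X_\infty\to\pi^{-1}(V)$ induces a weak equivalence on $\Sing$. An element of $U_-U$ is uniquely a product of root elements taken in a fixed order, negative roots first, and $\dot c$ belongs to $E(k)$. Thus $V$ is an affine space and $\pi$ has a section over $V$. It follows that $\pi^{-1}(V)\simeq V\times H$, and the projection to $H$ gives the first equivalence.

The surjection of simplicial groups $\Sing\Gamma(R)\to\Sing E(R)$ is a Kan fibration with contractible total space. Its fibre is $\Sing H(R)$, which gives the second equivalence.
\end{proof}

\begin{lem}\label{lem:deloop}
The maps $G\leftarrow E\to BH$, where the second classifies the principal bundle $\Gamma\to E$, are motivic equivalences.
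\end{lem}
\begin{proof}
The first map is an isomorphism on stalks by (G1). Since $H$ acts freely on $\Gamma$, the second is the realization of the simplicial map $\Gamma\times H^p\to H^p$, $p\geq0$. Each of these projections is an $\A^1$-homotopy equivalence, because $m_t$ contracts $\Gamma$. Motivic equivalences are stable under homotopy colimits.
\end{proof}

\section{Polynomial simplices in rank one}\label{section:plus}

In this section $G=\SL_2$, and $F$ is a field containing $k$. The next lemma rests on the amalgam decomposition of Nagao and Cohn \cite{Co}. Its homological use in one variable is due to Knudson \cite{Kn}.

\begin{lem}\label{lem:amalgam}
The map $B\SL_2(F)\to B\Sing E(F)$ is an isomorphism on integral homology, and its target is simply connected.
\end{lem}
\begin{proof}
Let $R$ be a polynomial ring over $F$, and write $D(R)=T(F)U(R)$ for the upper triangular subgroup of $\SL_2(R)$. The map
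$$\SL_2(F)*_{D(F)}D(R)\fl E(R)$$
is surjective. To see that it is injective, write a reduced word outside $\SL_2(F)$ as
$$g_0(1+f_1e_{12})g_1\cdots(1+f_me_{12})g_m,$$
where $m\geq1$, the $f_j$ are nonconstant, the $g_j$ are constant, and $g_1,\ldots,g_{m-1}\notin D(F)$. Its homogeneous part of degree $\sum\deg f_j$ is a nonzero multiple of $g_0e_{12}g_1\cdots e_{12}g_m$. This matrix is nonzero, since $e_{12}ge_{12}=g_{21}e_{12}$.

By Whitehead's theorem on amalgams, $BE(R)$ is the homotopy pushout of $B\SL_2(F)\leftarrow BD(F)\to BD(R)$. Take $R=F[\Delta^n]$ and realize. As $\Sing U(F)$ is contractible, $B\Sing E(F)$ is the homotopy pushout of
$$B\SL_2(F)\longleftarrow BD(F)\fl BT(F).$$
For $j>0$, the element $\mathrm{diag}(2,1/2)$ of the abelian group $T(F)$ acts on the rational vector space $H_j(U(F))=\bigwedge^j_\Q F$ by $4^j$. Hence $H_*(T(F),H_j(U(F)))=0$, and the right-hand map is a homology isomorphism. This proves the first assertion. The second holds because $\Sing E(F)$ is a quotient of the connected simplicial group $\Sing\Gamma(F)$.
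\end{proof}

\begin{theorem}\label{theorem:plus}
Let $G=\SL_2$. For every field $F\supset k$, there is a weak equivalence $\Sing X_\infty(F)\simeq\Omega^2B\SL_2(F)^+$.
\end{theorem}
\begin{proof}
The group $\SL_2(F)$ is perfect, so Lemma \ref{lem:amalgam} identifies $B\Sing E(F)$ with its plus construction. Now apply Proposition \ref{prop:elementary}.
\end{proof}

\begin{corol}\label{corol:injective}
The map $\pi_1\Sing E(F)\to\pi_1\Sing\SL_2(F)$ is injective.
\end{corol}
\begin{proof}
By Lemma \ref{lem:amalgam} and the Hurewicz theorem, the source is $H_2(\SL_2(F))$. Let $\Symp$ be the infinite symplectic group, and compose with the map $\pi_1\Sing\SL_2(F)\to H_2(B\Sing\Symp(F))$. The result is
$$H_2(\SL_2(F))\fl H_2(\Symp(F))\fl H_2(B\Sing\Symp(F)).$$
The first arrow is an isomorphism by Matsumoto's theorem \cite{Ma}. Hermitian $K$-theory is homotopy invariant for regular rings containing $1/2$ (Karoubi; see \cite{Ho}). So $\Symp(F)\to\Symp(F[\Delta^n])$ is a homology isomorphism for all $n$, and the second arrow is an isomorphism too.
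\end{proof}

\section{The loop space theorem}\label{section:loop}

\begin{theorem}\label{theorem:loop}
The $X_N$ are smooth affine varieties, and $X_\infty$ is motivically equivalent to $\Omega G$. If $r\geq2$, then $X_\infty$ is naive.
\end{theorem}

Smoothness is Proposition \ref{prop:smooth}. Proposition \ref{prop:elementary} gives $LX_\infty\simeq LH$, together with maps
\begin{equation}\label{eq:chain}
\Sing X_\infty\xrightarrow{\sim}\Sing H\simeq\Omega\Sing E\fl\Omega\Sing G\xrightarrow{\sim}\Omega LG.
\end{equation}
The last one is a sectionwise equivalence by (G2). These maps induce $\eta:LH\to\Omega LG$. In the fibre sequence $H\to\Gamma\to E\to BH$, the map $\Omega E\to H$ is the loop of $E\to BH$. Therefore, under the equivalence $LG\simeq LBH$ of Lemma \ref{lem:deloop}, $\eta$ is the canonical map $LH\to\Omega LBH$, up to reversal of loops.

\subsection{The case of rank at least two}
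\begin{proof}[Proof of Theorem \ref{theorem:loop} for $r\geq2$]
Let $R$ be smooth, and let $g\in G(R[\Delta^n])$ have a vertex in $E(R)$. By (G3), $g=g_0e$ with $g_0\in G(R)$ and $e\in E(R[\Delta^n])$. Evaluating at that vertex gives $g_0\in E(R)$, so $g\in E(R[\Delta^n])$. Thus $\Sing E(R)$ is a union of connected components of $\Sing G(R)$, and all the maps in \eqref{eq:chain} are sectionwise equivalences. Since $\Omega LG$ is local, so is $\Sing X_\infty$. This proves both the equivalence and the naivety.
\end{proof}

\subsection{The case of rank one}
\begin{proof}[Proof of Theorem \ref{theorem:loop} for $G=\SL_2$]
Let $D_1$ and $D_2$ be the open subsets of $\SL_2$ on which $g_{11}$ and $g_{21}$, respectively, are invertible. A matrix in $\SL_2$ with an invertible entry is a product of elementary matrices. Hence the union of presheaves $W=D_1\cup D_2$ is contained in $E$. We have $D_i\simeq\Gm\times\A^2$ and $D_1\cap D_2\simeq\Gm^2\times\A^1$. For smooth $R$, the space $\Sing W(R)$ is therefore the homotopy pushout of the projections
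$$R^\times\longleftarrow R^\times\times R^\times\fl R^\times,$$
which is $\Sigma(R^\times\wedge R^\times)$. The inclusion $W\to\SL_2$ is an isomorphism on stalks, and it yields the usual motivic equivalence $\Sigma\,\Gm\wedge\Gm\simeq\SL_2$. By (M4), $\pia_1\SL_2=\KMW$.

Consider the map induced by $\eta$,
$$\varphi:\pia_0H\fl\KMW.$$
Its composite with $H\to\pia_0H$ is the homomorphism
$$H(R)\fl\pi_0\Sing H(R)\simeq\pi_1\Sing E(R)\fl\KMW(R).$$
By (M1), $\varphi$ is a homomorphism of sheaves of groups. We claim that it is an isomorphism.

Each symbol $[a][b]$ is represented by a loop in $\Sing W(R)\subset\Sing E(R)$. Symbols generate the stalks of $\KMW$, so $\varphi$ is surjective.

Next, let $F$ be a finitely generated field over $k$. The map $\pi_0\Sing H(F)\to\pia_0H(F)$ is surjective by (M1). Its composite with $\varphi$ is injective by Corollary \ref{corol:injective} and (G2). Thus $\ker\varphi$ is trivial on fields. The fibre of $LH\to\KMW$ is a local space whose sheaf of components is $\ker\varphi$. By (M2), this sheaf is trivial, and the claim follows.

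In particular, $\pia_0H$ is strongly $\A^1$-invariant. By (M3), $\eta$ is an equivalence.
\end{proof}

\begin{rmq}
Naivety can fail in rank one. If $X_\infty$ is naive, then \eqref{eq:chain} and Lemma \ref{lem:amalgam} show that $B\SL_2(k)\to B\Sing\SL_2(k)$ is a homology isomorphism. Hutchinson and Wendt proved that this fails in degree three over many fields, including number fields \cite{HW}.
\end{rmq}

\subsection{$K$-theory and realizations}

\begin{corol}\label{corol:K}
Let $R$ be a smooth $k$-algebra of dimension $d$, let $i\geq0$, and take $G=\SL_n$ with $n\geq d+i+3$. Then $\pi_i\Sing X_\infty(R)\simeq K_{i+2}(R)$. In particular, $K_2(R)$ is the set of polynomial homotopy classes of morphisms $\Spec R\to X_\infty$.
\end{corol}
\begin{proof}
By Theorem \ref{theorem:loop}, the left-hand side is $\pi_{i+1}(L\SL_n)(R)$. For $m\geq n$, there is a motivic fibre sequence $\SL_m\to\SL_{m+1}\to\A^{m+1}\setminus\{0\}$ whose base is $(m-1)$-connected \cite[Chapters 6 and 7]{Mo2}. The Nisnevich cohomological dimension of $\Spec R$ is at most $d$, so the sections of this base over $R$ are $(m-1-d)$-connected. Since $m-1-d\geq i+2$, the group $\pi_{i+1}(L\SL_m)(R)$ does not depend on $m\geq n$.

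By (G2), it is therefore $\pi_{i+1}\Sing\SL(R)=\pi_{i+1}\Sing\GL(R)$. This is the Karoubi--Villamayor group $KV_{i+2}(R)$, which equals $K_{i+2}(R)$ for regular $R$ \cite[IV.11]{We}.
\end{proof}

\begin{corol}\label{corol:realization}
There are weak homotopy equivalences $X_\infty(\C)\simeq\Omega(G(\C))$ and $X_\infty(\R)\simeq\Omega(G(\R))$.
\end{corol}
\begin{proof}
Let $\rho$ be the complex or the real realization functor. It inverts motivic equivalences and preserves homotopy colimits and finite products. Thus $\rho(H)$ is a group object with classifying space $\rho(BH)$, and $\rho(BH)\simeq\rho(G)$ by Lemma \ref{lem:deloop}. Hence $\rho(X_\infty)\simeq\rho(H)\simeq\Omega\rho(G)$. The transition maps of the smooth varieties $X_N$ realize to closed embeddings of manifolds, so $\rho(X_\infty)$ is the union of these manifolds.
\end{proof}

\section{Cluster varieties of type $A$}\label{section:typeA}

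We return to the coordinates of Example \ref{exmp:SL2}. For every $m\geq1$, put
$$Y_m=\{P_m\neq0\}\subset\A^m,\qquad Z_m=\{P_m=0\}\subset\A^m.$$
By the recurrence, $P_m$ and $P_{m-1}$ generate the unit ideal. On $Z_m$ we can therefore solve $z_m=P_{m-2}/P_{m-1}$, which gives $Z_m\simeq Y_{m-1}$ for $m\geq2$. When $m$ is odd, the action
$$\lambda\cdot z=(\lambda z_1,\lambda^{-1}z_2,\ldots,\lambda z_m)$$
multiplies $P_m$ by $\lambda$. With $X_m^-=\{P_m=-1\}$, we obtain
\begin{equation}\label{eq:product}
X_m^-\simeq X_m,\qquad Y_m\simeq\Gm\times X_m^-.
\end{equation}
The next proof uses the method of Dubouloz, Pauli and \O stv\ae r for affine modifications \cite{DPO}.

\begin{lem}\label{lem:recursion}
For $n\geq1$, there is a motivic equivalence
$$\Sigma X_{2n+1}\simeq\Sigma\,\Gm^{\wedge2}\wedge(X_{2n-1})_+.$$
\end{lem}
\begin{proof}
The equation of $X_{2n+1}$ is $z_{2n+1}P_{2n}=1+P_{2n-1}$. The projection $p:X_{2n+1}\to\A^{2n}$ is thus an isomorphism over $Y_{2n}$. The scheme-theoretic preimage of $Z_{2n}$ is the smooth divisor $D\simeq X_{2n-1}^-\times\A^1$. Under $Z_{2n}\simeq Y_{2n-1}$, the map $D\to Z_{2n}$ is the projection to $X_{2n-1}^-$ followed by the inclusion.

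The function $P_{2n}$ trivializes the normal bundles of $D$ and $Z_{2n}$ compatibly. Homotopy purity \cite[\S 3, Theorem 2.23]{MV} is natural for such transverse maps. It identifies $X_{2n+1}/Y_{2n}\to\A^{2n}/Y_{2n}$ with
$$\Sigma\,\Gm\wedge(X_{2n-1}^-)_+\fl\Sigma\,\Gm\wedge(Y_{2n-1})_+.$$
By \eqref{eq:product}, the cofibre of this map is $\Sigma\,\Gm^{\wedge2}\wedge(X_{2n-1})_+$. It is also the cofibre of $p$, which is $\Sigma X_{2n+1}$ because $\A^{2n}$ is contractible.
\end{proof}

\begin{theorem}\label{theorem:typeA}
Let $X_{2n+1}$ be the cluster variety of type $A_{2n}$.
\begin{enumerate}
\item There is a motivic equivalence $\Sigma X_{2n+1}\simeq\bigvee_{i=1}^n\Sigma\,\Gm^{\wedge 2i}$.
\item There is a homotopy equivalence $X_{2n+1}(\C)\simeq J_n(S^2)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The variety $X_1$ is a point, and $\Sigma(X_+)\simeq S^1\vee\Sigma X$ for any pointed space $X$. So (1) follows from Lemma \ref{lem:recursion} by induction.

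For (2), we pass to complex points and integral homology. The proof of Lemma \ref{lem:recursion}, with the Thom isomorphism in place of purity, gives
\begin{equation}\label{eq:homology}
\widetilde H_i(X_{2n+1})\simeq H_{i-1}(Y_{2n-1},X^-_{2n-1})\simeq H_{i-2}(X_{2n-1}).
\end{equation}
Thus $H_i(X_{2n+1})$ is $\Z$ for $i=0,2,\ldots,2n$, and zero otherwise.

Let $j$ be the map that inserts four zeros on the left. It pulls $P_{m+4}$ back to $P_m$, and it commutes with $p$ and with the $\Gm$-action. Hence \eqref{eq:homology} is compatible with $j$. By induction on $n$, the map $j:X_{2n+1}\to X_{2n+5}$ is an isomorphism on $H_i$ for $i\leq2n+1$. Continuants are invariant under reversal of the variables, so the union along $j$ is isomorphic to $X_\infty$. Corollary \ref{corol:realization} now provides a map
$$f:X_{2n+1}(\C)\fl\Omega S^3\simeq J(S^2)$$
which is an isomorphism on $H_i$ for $i\leq2n+1$.

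The locus $P_1\cdots P_{2n}\neq0$ is a dense open torus in the smooth variety $X_{2n+1}$, with coordinates $P_1,\ldots,P_{2n}$. The fundamental group of $X_{2n+1}(\C)$ is therefore abelian, and it is trivial since $H_1=0$. By the Andreotti--Frankel theorem, $X_{2n+1}(\C)$ has the homotopy type of a complex of dimension at most $2n$. So $f$ can be deformed into $J_n(S^2)$. The resulting map is a homology isomorphism between simply connected complexes, hence a homotopy equivalence.
\end{proof}

\begin{corol}
The ring $H^*(X_{2n+1}(\C),\Z)$ has a basis $\gamma_0,\ldots,\gamma_n$ with $\deg\gamma_i=2i$ and $\gamma_i\gamma_j=\binom{i+j}{i}\gamma_{i+j}$, where $\gamma_m=0$ for $m>n$.
\end{corol}
\begin{proof}
This is the truncation of the divided power algebra $H^*(\Omega S^3,\Z)$.
\end{proof}

\begin{exmp}
The surface $z_1z_2z_3-z_1-z_3=1$, of type $A_2$, has the homotopy type of $S^2$. The fourfold of type $A_4$ has the rational cohomology ring of $\C\mathbb P^2$. It is not homotopy equivalent to $\C\mathbb P^2$, since $\gamma_1^2=2\gamma_2$.
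\end{exmp}

\end{document}
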